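\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage{enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}

\begin{document}

\title{\bf\Large Symmetry and uniqueness of large solutions for fully nonlinear elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract.} We consider solutions of
$$F(D^2u)=f(u)$$
which tend to $+\infty$ at the boundary of a bounded domain. Here $F$ is the Laplacian, a Pucci operator, or any homogeneous and rotationally invariant uniformly elliptic operator. Brezis conjectured that in a ball, for the Laplacian and a locally Lipschitz $f$, all such solutions are radial. We prove this for every $f$ which is nonnegative at infinity. More generally, we prove it unless the positive and negative parts of $f$ cancel asymptotically. Nothing is assumed about $f'$ at infinity. We also show that in every bounded $C^1$ domain the solution is unique as soon as $f$ is nondecreasing. Both results are new for the Laplacian.

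\smallskip
\noindent{\bf Keywords.} Large solution; Fully nonlinear equation; Symmetry; Uniqueness; Moving planes.

\smallskip
\noindent{\bf MSC2020.} 35B06, 35B44, 35A02, 35J60, 35J61.}

\section{Introduction and main results}\label{s1}

This paper is about radial symmetry and uniqueness for the problem
\begin{align}\label{P}\tag{P}
\left\{
\begin{array}{rcll}
F(D^2u)&=&f(u) &\mbox{in }\ \Omega,\\
u(x)&\to&+\infty &\mbox{as }\ x\to\partial\Omega,
\end{array}
\right.
\end{align}
where $\Omega\subset\R^N$ is a bounded domain, $N\ge2$, and $f\in C(\R)$. Its solutions are called \emph{large}. For the Laplacian and a positive nondecreasing $f$, Keller \cite{K} and Osserman \cite{O} found that their existence is governed by the condition
\begin{equation}\label{KO}
\int^\infty\Big(\int_0^tf\Big)^{-1/2}dt<\infty .
\end{equation}
See \cite{DDGR} for nonmonotone $f$, and \cite{AQ} for fully nonlinear operators.

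The moving planes method of Serrin \cite{S} and Gidas, Ni and Nirenberg \cite{GNN} shows that positive solutions of Dirichlet problems in a ball are radial; see also \cite{BN,DS}. A basic question is how much control of the nonlinearity it needs. Moreira dos Santos and Nornberg \cite{MN} treated fully nonlinear cooperative systems whose nonlinearities are sums of a Lipschitz function and a monotone function. Their hypothesis is a one-sided Lipschitz bound which holds up to the boundary value of the solution. In problem \eqref{P} this uniformity is lost even for smooth $f$, and it is not clear that the planes can move at all. The following conjecture of H.~Brezis is recorded by Porretta and V\'eron \cite{PV}:
\begin{center}
\emph{if $f$ is locally Lipschitz, every large solution of $\Delta u=f(u)$ in a ball is radial.}
\end{center}
After earlier work by McKenna, Reichel and Walter \cite{MRW}, this was proved in \cite{PV} for $f$ convex near infinity, and by Costin and Dupaigne \cite{CD} when $f(t)+Kt$ is nondecreasing for large $t$. Cort\'azar, Elgueta and Garc\'ia-Meli\'an \cite{CEG} replaced $Kt$ by faster growing functions, such as $Kt^p$, under restrictions related to the growth of $f$. In these works $f$ is nonnegative at infinity, and in addition $f'$ obeys a lower bound there.

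A second long-standing question is whether \eqref{P} has at most one solution in a smooth domain when $f$ is nondecreasing. The comparison principle does not apply directly, because one does not know that the difference of two solutions vanishes at the boundary. Uniqueness is classical for power-like $f$ \cite{LN,BM}. It holds in rough domains under convexity or superadditivity conditions on $f$ \cite{MV,LMV}. For a general nondecreasing $f$ it is known in the ball \cite{CD,CDG}. Costin, Dupaigne and Goubet \cite{CDG} also reached mean convex domains, with a convexity hypothesis at infinity. To our knowledge the general case has remained open.

We remove the lower bound on $f'$ from the first problem and answer the second. Our hypotheses on $F:\mathbb S^N\to\R$, where $\mathbb S^N$ is the space of real symmetric matrices, are
\begin{itemize}
\item[$(H_0)$] $F(Q^tXQ)=F(X)$ for every orthogonal matrix $Q$;
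\item[$(H_1)$] $\M^-(X-Y)\le F(X)-F(Y)\le\M^+(X-Y)$;
\item[$(H_2)$] $F(sX)=sF(X)$ for $s\ge0$.
\end{itemize}
Here $\M^\pm$ are the Pucci operators, recalled in Section \ref{s2}. These three hypotheses are in force throughout, and solutions are continuous viscosity solutions. For symmetry we use the condition of \cite{GNN,MN}, but only on bounded sets:
\begin{itemize}
\item[$(H_3)$] $f$ is the sum of a locally Lipschitz function and a nonincreasing function.
\end{itemize}
Finally, for a unit vector $e$ let $a_+=F(e\otimes e)$ and $a_-=-F(-e\otimes e)$, and set
\begin{equation}\label{defs}
g=\frac{f^+}{a_+}-\frac{f^-}{a_-},\qquad G(t)=\int_0^tg,\qquad \Gamma(t)=1+\int_0^t|g|,\qquad
\theta=\liminf_{t\to+\infty}\frac{G(t)}{\Gamma(t)} .
\end{equation}
For the Laplacian, $g=f$. The existence of a large solution in a ball already forces $\theta\ge0$; see Proposition \ref{nec}. We only exclude equality:
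\begin{itemize}
\item[$(H_4)$] $\theta>0$.
\end{itemize}

\begin{teo}\label{Tsym}
Let $\Omega$ be a ball of radius $R$ centered at the origin, and assume $(H_3)$ and $(H_4)$. Then every solution of \eqref{P} is radial, and $\partial_ru>0$ for $0<r<R$.
\end{teo}

When a solution exists, $(H_4)$ is automatic unless the negative part of $f$ is superlinear. We thus obtain the following statement.

\begin{corol}\label{Cor}
Let $f$ be locally Lipschitz. Assume that $f(t)\ge0$ for large $t$, or merely that $f(t)\ge-Ct$ for large $t$. Then every solution of \eqref{P} in a ball is radial.
\end{corol}

This proves the conjecture of Brezis in the whole class of nonlinearities that are nonnegative at infinity, which is the setting of the Keller--Osserman theory. An example is $f(t)=t^3(1+\sin e^{t^2})$. For the Laplacian, Theorem \ref{Tsym} also covers $f(t)=t^3(c+\sin e^{t^2})$ for every $c>0$. We do not settle the borderline case $\theta=0$.

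\begin{teo}\label{Tuniq}
Let $\Omega$ be a bounded $C^1$ domain, and let $f$ be continuous.
\begin{enumerate}[(i)]
\item If $f$ is nondecreasing near $+\infty$, then any two solutions $u,v$ of \eqref{P} satisfy $u(x)-v(x)\to0$ as $x\to\partial\Omega$.
\item If $f$ is nondecreasing, then \eqref{P} has at most one solution.
\end{enumerate}
\end{teo}

Neither proof linearizes the equation near the boundary. Porretta and V\'eron \cite{PV} observed that symmetry follows once the tangential gradient is negligible with respect to the radial one. We use this idea only on a sequence of level sets, which we are free to choose. First, in the spirit of \cite{CD,CEG}, we trap each high level set in a very thin annulus. Then the Hardy--Littlewood maximal inequality selects levels near which $|f|$ has small averages at all scales. The key step, Lemma \ref{grad}, is a gradient estimate which holds on such a level, whatever $f$ does elsewhere. It rests on the method of Ishii and Lions \cite{IL}, applied to inequalities that hold only for a range of gradients, much as in \cite{IS}.

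For Theorem \ref{Tuniq} we compare $v(y)$ with $u(x)$, where $x$ lies in an outward cone at $y$. The aperture of the cone varies quickly across a thin boundary layer, and this variation absorbs all the errors caused by the geometry of $\Omega$. The device is related to Caffarelli's sup-convolutions with variable radii \cite{C}.

Section \ref{s2} collects notation and a comparison lemma for the radial envelopes of a solution. The results above are proved in Section \ref{s3}. In Section \ref{s4} we discuss the hypotheses and apply the method to singular Dirichlet problems.

\section{Preliminaries and notations}\label{s2}

The Pucci operators with constants $0<\alpha\le\beta$ are
$$\M^+(X)=\sup_{\alpha I\le A\le\beta I}\mathrm{tr}(AX),\qquad \M^-(X)=\inf_{\alpha I\le A\le\beta I}\mathrm{tr}(AX).$$
We use the following standard facts on viscosity solutions, in which $k,k_1,k_2$ are continuous functions of the space variable.

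\begin{itemize}
\item Solutions of $F(D^2u)=k$ are locally $C^{1,\gamma}$ \cite{CC}.
\item If $F(D^2u_i)=k_i$, then $\M^-(D^2(u_1-u_2))\le k_1-k_2\le\M^+(D^2(u_1-u_2))$ \cite[Proposition 2.1]{DS}.
\item Nonnegative solutions of $\M^-(D^2w)\le Lw$ satisfy the strong maximum principle and the Hopf lemma \cite{BD}. We refer to these as SMP and Hopf.
\item The theorem on sums \cite[Theorem 3.2]{CIL}. Let $F(D^2v_1)\ge k_1$ near $\bar y$ and $F(D^2v_2)\le k_2$ near $\bar x$. Suppose that $v_1(y)-v_2(x)-\psi(x,y)$, with $\psi\in C^2$, has a local maximum at $(\bar x,\bar y)$. Then for each $s>0$ there are $X,Y\in\mathbb S^N$ with $F(Y)\ge k_1(\bar y)$, $F(X)\le k_2(\bar x)$ and
\begin{equation}\label{sums}
Y\eta\cdot\eta-X\xi\cdot\xi\le D^2\psi(\bar x,\bar y)(\xi,\eta)\cdot(\xi,\eta)+s(|\xi|^2+|\eta|^2)\quad\text{for all }\xi,\eta\in\R^N.
\end{equation}
\end{itemize}

The reflection of $x=(x_1,x')$ in the plane $\{x_1=\lambda\}$ is $x^\lambda=(2\lambda-x_1,x')$, and we write $U^\lambda(x)=u(x)-u(x^\lambda)$. Dilations only multiply $f$ by a positive constant. So in Theorem \ref{Tsym} we may take $\Omega$ to be the unit ball $B$.

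For $t,\tau\in\R$, let $K(t,\tau)$ be the unique number $K$ such that
$$F\big(K\,e\otimes e+\tau(I-e\otimes e)\big)=f(t).$$
By $(H_0)$ it does not depend on the unit vector $e$. By $(H_1)$ and $(H_2)$, $K$ is continuous and, with $\Lambda=(N-1)\beta/\alpha$,
\begin{equation}\label{Kprop}
K(t,0)=g(t),\qquad 0\le K(t,\tau)-K(t,\tau')\le\Lambda(\tau'-\tau)\quad\text{for }\tau\le\tau'.
\end{equation}

Let $u$ solve \eqref{P} in $B$. Its radial envelopes
$$m(r)=\min_{|x|=r}u,\qquad M(r)=\max_{|x|=r}u$$
are locally Lipschitz in $(0,1)$. If $\phi$ touches $M$ from above at $r$, then $\phi(|x|)$ touches $u$ from above, so $\phi''(r)\ge K(M(r),\phi'(r)/r)$. The right side is locally bounded, hence $M$ is locally semiconvex. Likewise $m$ is locally semiconcave. We denote their right derivatives by $m'$ and $M'$. They satisfy, as measures,
\begin{equation}\label{env}
m''\le K(m,m'/r),\qquad M''\ge K(M,M'/r).
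\end{equation}
For $t>t_*:=\max\{0,\max_{|x|\le1/2}u\}$ we set
$$r_-(t)=\min\{|x|:u(x)\ge t\},\qquad r_+(t)=\max\{|x|:u(x)\le t\}.$$
These functions are nondecreasing, and $1/2<r_-(t)\le|x|\le r_+(t)<1$ whenever $u(x)=t$. Also $M(r_-(t))=m(r_+(t))=t$.

\begin{lem}\label{comp}
Let $t_0>t_*$, and let $p$ be positive and locally Lipschitz on $[t_0,\infty)$.
\begin{enumerate}[(a)]
\item If $p(t_0)\ge m'(r_+(t_0))$ and $pp'\ge K(t,p/r_+)$ a.e., then $1-r_+(t)\ge\int_t^\infty ds/p(s)$ for $t\ge t_0$.
\item If $p(t_0)\le M'(r_-(t_0))$ and $pp'=K(t,p/r_-)$ a.e., then $1-r_-(t)\le\int_t^\infty ds/p(s)$ for $t\ge t_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) On $[r_+(t_0),1)$ we have $m\ge t_0$ and $r\le r_+(m(r))$. Set $q=p(m)$ and $Z=m'-q$. At almost every point where $Z>0$, the chain rule and \eqref{Kprop} give $q'\ge K(m,q/r)\,m'/q$ and $K(m,m'/r)\le K(m,q/r)$. By \eqref{env},
$$Z'\le-\frac{K(m,q/r)}{q}\,Z\qquad\text{a.e. in }\{Z>0\},$$
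and the coefficient is locally bounded. The singular part of $Z'$ is nonpositive, and $Z\le0$ initially. Gronwall's lemma gives $Z\le0$, that is, $m'/p(m)\le1$. Now integrate from $r_+(t)$ to $1$.

(b) Set $q=p(M)$ and $Z=q-M'$, on the maximal interval starting at $r_-(t_0)$ on which $M\ge t_0$. Since $r\ge r_-(M(r))$, we have $K(M,M'/r)\ge K(M,q/r_-(M))$ where $Z>0$. Hence $Z'\le-K(M,q/r_-(M))Z/q$ a.e.\ in that set, and as before $Z\le0$. Thus $M'\ge p(M)>0$ and the interval extends up to $1$. Integration gives the claim.
\end{proof}

\section{Proofs of the main theorems}\label{s3}

Until the end of the proof of Theorem \ref{Tsym}, $u$ is a solution of \eqref{P} in $B$. Constants $c,C$ may depend on $u$, but not on the level $t$ or on $\eps$. We begin with the restrictions that the existence of $u$ puts on $f$.

\begin{prop}\label{nec}
If $f$ is continuous and \eqref{P} has a solution in $B$, then
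$$\int_0^\infty\Gamma^{-1/2}<\infty,\qquad \lim_{t\to\infty}\frac{t^2}{\Gamma(t)}=0,\qquad\inf_{t\ge0}G(t)>-\infty .$$
In particular $\theta\ge0$. If $f(t)\ge-Ct$ for large $t$, then $\theta=1$.
\end{prop}

\begin{proof}
Fix $t_0>t_*$. By \eqref{Kprop}, Lemma \ref{comp}(a) applies whenever $pp'\ge g$ and $p(t_0)^2\ge2C_0$, for a suitable $C_0>0$. The choice $p^2/2=\Gamma+C_0$ gives the first assertion. The second follows because $\Gamma$ is nondecreasing.

Next take $\eta>0$ and
$$\tfrac12\,p(t)^2=\eta+G(t)-\min\Big\{G(t_0)-C_0,\ \min_{[t_0,t]}G\Big\}.$$
The set where $p^2=2\eta$ does not depend on $\eta$. If $G$ were unbounded below, the locally Lipschitz function $G$ would map this set onto a half-line, so the set would have positive measure. For small $\eta$ this contradicts $\int_{t_0}^\infty ds/p\le1$.

Finally, if $f(t)\ge-Ct$ for large $t$, then $\Gamma-G=O(t^2)=o(\Gamma)$.
\end{proof}

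The next lemma says that high level sets lie in very thin annuli.

\begin{lem}\label{flat}
Assume $(H_4)$. There are $t_0>t_*$ and a locally Lipschitz function $p>0$ on $[t_0,\infty)$ such that
\begin{equation}\label{pprop}
c\,\Gamma\le p^2\le2\Gamma,\qquad |pp'|\le|g|+2\Lambda p\quad\text{a.e.},
\end{equation}
and such that, with $\Psi(t)=\int_t^\infty ds/p(s)$,
\begin{equation}\label{thin}
0\le|x|-1+\Psi(u(x))\le C\,\frac{\Psi(u(x))}{p(u(x))^2}\qquad\text{whenever $u(x)$ is large.}
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: construction of $p$.} Let $W(t)=G(t)-2\Lambda\int_0^t\sqrt{2\Gamma}$. The integral is at most $t\sqrt{2\Gamma(t)}=o(\Gamma(t))$, by Proposition \ref{nec}. So $W\ge\theta\Gamma/2$ for large $t$, and $W\to\infty$. Consider the set of $t_0>t_*$ such that
$$W(t)\ge W(t_0)\quad\text{for all }t\ge t_0.$$
Its image under $W$ contains a half-line, so it has positive measure. On the other hand, $M$ maps the set of points where its derivative vanishes or does not exist to a null set. We can therefore fix such a $t_0$ with $M'(r_-(t_0))>0$.

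Let $E$ be the Carath\'eodory solution of
$$E'=K\big(t,\sqrt{2E}/r_-(t)\big),\qquad E(t_0)=\min\big\{1,\tfrac12M'(r_-(t_0))^2\big\}.$$
As long as $E>0$, \eqref{Kprop} gives $g-2\Lambda\sqrt{2E}\le E'\le g$. Hence $E\le\Gamma$, then $E'\ge W'$, and then $E\ge E(t_0)+W-W(t_0)\ge E(t_0)$. So $E$ exists on $[t_0,\infty)$, and $p=\sqrt{2E}$ satisfies \eqref{pprop}. In particular $\Psi$ is finite and $p(s)\le Cp(t)$ for $s\le t$. Lemma \ref{comp}(b) gives $r_-\ge1-\Psi$.

\smallskip
\emph{Step 2: the outer radius.} Let
$$\Theta(t)=C_0+4\Lambda\int_{t_0}^tp\,(r_+-r_-),\qquad\tilde p=\sqrt{p^2+2\Theta},$$
with $C_0>0$ so large that $\tilde p(t_0)\ge m'(r_+(t_0))$. By \eqref{Kprop} and $r_\pm>1/2$,
$$\tilde p\tilde p'=K(t,p/r_-)+4\Lambda p\,(r_+-r_-)\ge K(t,p/r_+)\ge K(t,\tilde p/r_+).$$
Lemma \ref{comp}(a) now yields
\begin{equation}\label{sand}
1-\Psi\le r_-\le r_+\le1-\Psi+d,\qquad d(t):=\int_t^\infty\Big(\frac1p-\frac1{\tilde p}\Big)\le\int_t^\infty\frac{\Theta}{p^3}.
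\end{equation}
The function $d$ is finite and nonincreasing. So for $s\ge t$,
$$\Theta(s)\le\Theta(t)+4\Lambda\,d(t)\int_t^sp\le\Theta(t)+C\,d(t)\,p(s)^2\,\Psi(t).$$
Inserting this in \eqref{sand}, we get $d\le C\Theta\Psi/p^2+Cd\,\Psi^2$. Since $\Psi\to0$, it follows that $d\le C\Theta\Psi/p^2$ for large $t$. Then $\Theta'\le4\Lambda pd\le C\Theta\Psi/p$. As $\Psi/p$ is integrable, $\Theta$ is bounded. Thus $d\le C\Psi/p^2$, and \eqref{thin} follows from \eqref{sand}.
\end{proof}

We now turn flatness into a gradient bound. The right side of the equation below may be arbitrarily large. Only its averages around one level are controlled.

\begin{lem}\label{grad}
There are $\eps_0,L>0$, depending only on $N,\alpha,\beta$, with the following property. Let $0<\eps\le\eps_0$, $|e|=1$ and $k\in C([-2,2])$. Let $v\in C^1(\overline B)$ satisfy $F(D^2v)=k(v)$ in $B$, with
$$v(0)=0,\qquad|v(x)-e\cdot x|\le\eps\ \text{ in }B,\qquad\int_{-s}^s|k|\le\eps s\ \text{ for }0<s\le2.$$
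Then $|Dv(0)-e|\le L\eps$.
\end{lem}

\begin{proof}
Let $c_0=8/\alpha$, and define $\chi\in C^2([-2,2])$ by
$$\chi''=c_0(\eps-|k|),\qquad\chi(0)=\chi'(0)=0.$$
The hypothesis on $k$ gives $0\le s\chi'(s)\le c_0\eps s^2$. Hence $0\le\chi\le2c_0\eps$, and $|\chi'|\le2c_0\eps\le1/2$ if $\eps_0$ is small. Set
$$v_1=v-\chi(v)-e\cdot x,\qquad v_2=v+\chi(v)-e\cdot x .$$
In the open set $\mathcal O=\{x\in B:1/2<|Dv|<2\}$, hypotheses $(H_1)$ and $(H_2)$ give
\begin{align*}
F(D^2v_1)&=F\big((1-\chi'(v))D^2v+c_0(|k(v)|-\eps)\,Dv\otimes Dv\big)\\
&\ge-2|k(v)|+\tfrac14\alpha c_0|k(v)|-4\beta c_0\eps=-4\beta c_0\eps .
\end{align*}
This holds in the viscosity sense, because $s\mapsto s-\chi(s)$ is an increasing $C^2$ diffeomorphism and the computation can be made on test functions. The function $v_2$ is treated in the same way. Thus, for some $C_1=C_1(\alpha,\beta)$,
$$v_1\le v_2\ \text{ and }\ |v_i|\le C_1\eps\ \text{ in }\overline B,\qquad F(D^2v_1)\ge-C_1\eps\ \text{ and }\ F(D^2v_2)\le C_1\eps\ \text{ in }\mathcal O .$$

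Let $L=(9N\beta+3)C_1/\alpha$. We claim that, on $\overline B\times\overline B$,
\begin{equation}\label{IL}
v_1(y)-v_2(x)-L\eps\Big(|x-y|-\frac{|x-y|^2}8\Big)-2C_1\eps\,(|x|^2+|y|^2)\le0 .
\end{equation}
Suppose that the left side has a positive maximum at $(\bar x,\bar y)$. Then $\bar x,\bar y\in B$, since $|v_i|\le C_1\eps$, and $\bar x\ne\bar y$, since $v_1\le v_2$. Moreover $|Dv_1(\bar y)|$ and $|Dv_2(\bar x)|$ are at most $(L+4C_1)\eps$. So $\bar x,\bar y\in\mathcal O$ if $\eps_0$ is small.

Apply \eqref{sums} with $s=C_1\eps/2$. Taking $\xi=\eta$ shows that the matrix $Y-X-9C_1\eps I$ is nonpositive. Taking $\xi=-\eta=(\bar x-\bar y)/|\bar x-\bar y|$ shows that it has an eigenvalue at most $-L\eps$. Hence
$$-2C_1\eps\le F(Y)-F(X)\le\M^+(Y-X)\le9N\beta C_1\eps-\alpha L\eps=-3C_1\eps ,$$
a contradiction. This proves \eqref{IL}.

With $x=0$, \eqref{IL} gives $v_1(y)\le L\eps|y|+2C_1\eps|y|^2$. Since $v_1(0)=0$ and $Dv_1(0)=Dv(0)-e$, the lemma follows.
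\end{proof}

\begin{prop}\label{good}
Assume $(H_4)$. For every $\eps>0$ there are arbitrarily large levels $t$ such that
\begin{equation}\label{normal}
\Big|\frac{Du(x)}{p(t)}-\frac{x}{|x|}\Big|\le\eps\qquad\text{at every point of }\{u=t\}.
\end{equation}
\end{prop}

\begin{proof}
It suffices to obtain the bound $C\eps$ for small $\eps$. The derivative of $\Gamma^{-1/2}$ belongs to $L^1(0,\infty)$. By the weak type inequality for the Hardy--Littlewood maximal function, every $t>1$ outside a set of finite measure satisfies
\begin{equation}\label{HL}
\Gamma(t-s)^{-1/2}-\Gamma(t+s)^{-1/2}\le\eps s\qquad\text{for all }0<s\le1.
\end{equation}
Take such a $t$ and write $P=p(t)$. We may assume that $t$ is so large that $P^{-1}\le\eps$, $\Psi(t-1)\le\eps$, and \eqref{thin} holds where $u\ge t-1$.

Let $0<s\le2/P$. Then $s\le C\Gamma(t)^{-1/2}$, so \eqref{HL} gives $\Gamma(t+s)\le2\Gamma(t)$. Using \eqref{HL} again,
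\begin{equation}\label{avg}
\int_{t-s}^{t+s}|g|=\Gamma(t+s)-\Gamma(t-s)\le2\,\Gamma(t+s)^{3/2}\eps s\le C\eps P^3s .
\end{equation}
By \eqref{pprop} and \eqref{avg}, we have $|p(t')^2-P^2|\le C\eps P^2+C\le C\eps P^2$ for $|t'-t|\le2/P$. For these $t'$, therefore,
$$\Psi(t)-\Psi(t')=(t'-t)/P+O(\eps P^{-2}).$$

Let $u(x_0)=t$ and $e=x_0/|x_0|$. Applying \eqref{thin} at $x$ and at $x_0$, we get
\begin{equation}\label{lin}
P\,(u(x)-t)=P^2(|x|-|x_0|)+O(\eps)\qquad\text{whenever }P\,|u(x)-t|\le2 .
\end{equation}
If $|x-x_0|\le P^{-2}$, the right side is at most $3/2$ in absolute value. By continuity along rays from $x_0$, the quantity $P|u-t|$ never reaches $2$ within this distance. Since $u\to\infty$ at $\partial B$, the closed ball of center $x_0$ and radius $P^{-2}$ lies in $B$, and \eqref{lin} holds in it.

Thus $v(z)=P\,(u(x_0+P^{-2}z)-t)$ satisfies $v(0)=0$ and $|v(z)-e\cdot z|\le C\eps$ for $|z|\le1$. It solves $F(D^2v)=k(v)$ with $k(s)=P^{-3}f(t+s/P)$. By \eqref{avg}, $\int_{-s}^s|k|\le C\eps s$ for $0<s\le2$. Lemma \ref{grad} gives $|Du(x_0)/P-e|\le C\eps$.
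\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{Tsym}}]
Fix $\eps\in(0,1/4)$. Choose a level $t$ satisfying \eqref{normal}, so large that $u<t$ in $\{|x|\le1-\eps\}$. By \eqref{normal},
\begin{equation}\label{trans}
u_{x_1}>0\qquad\text{on }\{u=t\}\cap\{x_1>\eps\}.
\end{equation}
We move the planes in the sublevel set $\{u<t\}$, whose caps are $\Sigma_\lambda=\{u<t\}\cap\{x_1>\lambda\}$.

\smallskip
\emph{Step 1: the reflected caps stay inside.} We claim that
\begin{equation}\label{inside}
u(x^\lambda)<t\qquad\text{if }\ u(x)\le t\ \text{ and }\ x_1>\lambda\ge2\sqrt\eps .
\end{equation}
Suppose first that $x_1^\lambda>\eps$. If we had $u(x^\lambda)\ge t$, then by \eqref{trans} we would have $u>t$ on the rest of the segment from $x^\lambda$ to $x$, contrary to $u(x)\le t$. If instead $x_1^\lambda\le\eps$, then $|x|^2-|x^\lambda|^2=2\lambda(x_1-x_1^\lambda)\ge4\eps$. So $|x^\lambda|<1-\eps$, and \eqref{inside} holds again.

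\smallskip
\emph{Step 2: $U^\lambda\ge0$ in $\Sigma_\lambda$ for all $\lambda\ge2\sqrt\eps$.} Otherwise, let $\mu$ be the supremum of the $\lambda\ge2\sqrt\eps$ for which this fails. By continuity $U^\mu\ge0$ in $\Sigma_\mu$. Using $(H_0)$, and $(H_3)$ on the bounded interval $[\min u,t]$, we find a constant $L_t$ such that
$$\M^-(D^2U^\mu)\le f(u(x))-f(u(x^\mu))\le L_t\,U^\mu\qquad\text{in }\Sigma_\mu .$$
By \eqref{inside}, $U^\mu>0$ on $\{u=t\}\cap\{x_1>\mu\}$, and this set meets the boundary of each component of $\Sigma_\mu$. So SMP gives $U^\mu>0$ on $\{u\le t\}\cap\{x_1>\mu\}$.

There are $\lambda_j\to\mu$ and $y_j\in\Sigma_{\lambda_j}$ with $U^{\lambda_j}(y_j)<0$. A subsequence of $(y_j)$ converges to a point $\bar x$ of the compact set $\{u\le t\}$, with $\bar x_1\ge\mu$ and $U^\mu(\bar x)\le0$. Hence $\bar x_1=\mu$. The mean value theorem between $y_j$ and its reflection then gives $u_{x_1}(\bar x)\le0$. If $u(\bar x)=t$, this contradicts \eqref{trans}. If $u(\bar x)<t$, it contradicts Hopf, which gives $2u_{x_1}(\bar x)=U^\mu_{x_1}(\bar x)>0$.

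\smallskip
\emph{Step 3: conclusion.} Letting $\eps\to0$, we obtain $U^\lambda\ge0$ in $B\cap\{x_1>\lambda\}$ for all $\lambda\ge0$. By $(H_0)$ the same holds in every direction, so $u$ is radial. For $0<\lambda<1$ the function $U^\lambda$ is unbounded, hence not identically zero. SMP and Hopf then give $u_{x_1}(\lambda,0,\dots,0)>0$.
\end{proof}

Corollary \ref{Cor} follows from Theorem \ref{Tsym} and the last assertion of Proposition \ref{nec}.

\medskip
We turn to Theorem \ref{Tuniq}. Let $\Omega$ be a bounded $C^1$ domain. Write $\Omega=\{\varphi<0\}$, with $\varphi\in C^1(\R^N)$ and $D\varphi\neq0$ on $\partial\Omega$. After multiplying $\varphi$ by a smooth positive function, $|D\varphi|$ is as close to $1$ on $\partial\Omega$ as we wish. We can then fix a smooth unit vector field $e$ near $\partial\Omega$, and $r_0>0$, such that
\begin{equation}\label{field}
|D\varphi(x)-e(y)|\le\tfrac1{16}\qquad\text{if }\ \mathrm{dist}(y,\partial\Omega)\le r_0\ \text{ and }\ |x-y|\le r_0 .
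\end{equation}
Let $S_\eps=\{-\eps\le\varphi<0\}$, and let $\varphi_\eps$ be the mollification of $\varphi$ at scale $\eps$ by an even kernel. As $\eps\to0$ the layer $S_\eps$ shrinks to $\partial\Omega$, and uniformly in it
$$|\varphi_\eps-\varphi|=o(\eps),\qquad|D\varphi_\eps-e|\le\tfrac1{16},\qquad|D^2\varphi_\eps|=o(1/\eps).$$
In particular $\sigma:=3-\varphi_\eps/\eps\in[2,5]$ there. For $\delta,h>0$, $y\in S_\eps$ and $z=x-y$, define
$$\omega(y)=\tfrac18+\delta\log\sigma(y),\qquad\varrho=\sqrt{|z|^2+h^2},\qquad\Phi(x,y)=e(y)\cdot z-\omega(y)\,\varrho .$$
For fixed $y$, the set $\{\Phi\ge0\}$ is a rounded cone pointing out of $\Omega$.

\begin{lem}\label{cone}
There is $\delta>0$ such that the following holds for all small $\eps$, uniformly in $h$. We have $1/8\le\omega\le1/4$ in $S_\eps$. If $y\in S_\eps$ and $\varrho\le16\eps$, there is a matrix $J=\mu Q$, with $Q$ orthogonal and
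\begin{equation}\label{mu}
0<\mu^2\le1-\frac{\delta\varrho}{40\,\eps},
\end{equation}
such that $D\Phi(x,y)\cdot(J\eta,\eta)=0$ for all $\eta\in\R^N$. Moreover, the matrix $Z\in\mathbb S^N$ defined by $Z\eta\cdot\eta=D^2\Phi(x,y)(J\eta,\eta)\cdot(J\eta,\eta)$ satisfies $\M^-(Z)\ge0$.
\end{lem}

\begin{proof}
Let $\delta\le1/320$, which gives the bounds on $\omega$. Below, $C$ depends only on $N$, and $o(1)$ refers to $\eps\to0$ with $\delta$ fixed, uniformly in $x,y,h$.

Write $\Phi(x,y)=\phi(z,y)$, so that $\Phi_x=\phi_z$ and $\Phi_y=\phi_y-\phi_z$. The derivatives of $e$ are bounded independently of $\eps$, and $|z|\le\varrho$. Direct differentiation gives
\begin{gather*}
\phi_z=e-\omega\,\frac z\varrho,\qquad
\phi_y=\frac{\delta\varrho}\eps\Big(\frac{D\varphi_\eps}\sigma+o(1)\Big),\qquad
\phi_{yy}=\frac{\delta\varrho}{\eps^2}\Big(\frac{D\varphi_\eps\otimes D\varphi_\eps}{\sigma^2}+o(1)\Big),\\
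|\phi_{zz}|\le\frac C\varrho,\qquad|\phi_{zy}|\le\frac{C\delta}\eps .
\end{gather*}
We have $|\phi_z-e|\le1/4$, so $\phi_z\cdot D\varphi_\eps\ge1/2$. For small $\eps$ it follows that $\phi_z\cdot\phi_y\ge\delta\varrho/(20\eps)$ and $|\phi_y|\le\delta\varrho/\eps\le1/20$. Hence
$$|\phi_z-\phi_y|^2\le|\phi_z|^2-\frac{\delta\varrho}{20\,\eps}.$$
So $\mu=|\phi_z-\phi_y|/|\phi_z|$ satisfies \eqref{mu}.

Let $Q$ be the rotation that takes the direction of $\phi_z-\phi_y$ to that of $\phi_z$ and fixes the vectors orthogonal to both. Then $J^t\phi_z=\phi_z-\phi_y$, which is the required orthogonality. Also $|J-I|\le C|\phi_y|\le C\delta\varrho/\eps$. With $\zeta=(J-I)\eta$,
\begin{align*}
Z\eta\cdot\eta&=\phi_{zz}(\zeta,\zeta)+2\phi_{zy}(\zeta,\eta)+\phi_{yy}(\eta,\eta)\\
&\ge\frac{\delta\varrho}{\eps^2}\Big(\frac{(D\varphi_\eps\cdot\eta)^2}{25}-(C\delta+o(1))|\eta|^2\Big).
\end{align*}
Thus $\M^-(Z)\ge\delta\varrho\,\eps^{-2}\big(\alpha/30-N\beta(C\delta+o(1))\big)$. This is positive if we choose first $\delta$ and then $\eps$ small.
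\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{Tuniq}}]
Since $\Omega$ satisfies a uniform exterior cone condition, there is $b\in C^2(\Omega)\cap C(\overline\Omega)$ with
$$\M^+(D^2b)=-1\ \text{ and }\ b>0\ \text{ in }\Omega,\qquad b=0\ \text{ on }\partial\Omega;$$
see \cite{CKLS,CC}. For any $A>0$, the function $u+Ab$ has an interior minimum, at which $f(u)\ge F(-AD^2b)\ge A$. So $f$ is unbounded above on $[\min u,\infty)$. Hence $f$ is nonnegative and nondecreasing on some half-line $[t_1,\infty)$.

Fix $\delta$ and $\eps$ as in Lemma \ref{cone}. We take $\eps<r_0/16$ so small that $u,v\ge t_1$ and $\mathrm{dist}(\cdot,\partial\Omega)\le r_0$ in $S_\eps$. Then fix $A>0$ so large that $\tilde v=v-Ab$ satisfies
\begin{equation}\label{inner}
\tilde v\le\min_\Omega u\qquad\text{on }\{\varphi=-\eps\}.
\end{equation}
By $(H_1)$, $F(D^2\tilde v)\ge f(v)+A$. We claim that, for every $h>0$,
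\begin{equation}\label{claim}
w(x,y):=\tilde v(y)-u(x)\le0\quad\text{on }\ \mathcal R=\{(x,y)\in\Omega\times S_\eps:\ |x-y|\le r_0,\ \Phi(x,y)\ge0\}.
\end{equation}

\smallskip
\emph{Step 1: location of a positive maximum.} On $\mathcal R$, \eqref{field} gives
$$\eps\ge-\varphi(y)>\varphi(x)-\varphi(y)\ge e(y)\cdot z-\frac{|z|}{16}\ge\frac\varrho{16}\ge\frac h{16}.$$
So $\varrho<16\eps$, $x$ lies in the interior of $S_\eps$, and $y$ stays in a compact subset of $\Omega$. Suppose that \eqref{claim} fails. Since $u\to+\infty$ at $\partial\Omega$, the function $w$ attains a positive maximum on $\mathcal R$, and the set of maximum points is compact. By \eqref{inner} this set lies in the open set
$$\mathcal U=\{(x,y):\ -\eps<\varphi(x),\varphi(y)<0,\ \ \varrho<16\eps,\ \ w(x,y)>0\}.$$
Let $\mathcal K\subset\mathcal U$ be a compact neighborhood of it, and let $(x_j,y_j)$ maximize $w-j(\Phi^-)^3$ on $\mathcal K$. As $j\to\infty$, every limit point of $(x_j,y_j)$ belongs to $\mathcal R$ and maximizes $w$ there. So we can fix $j$ such that $(\bar x,\bar y)=(x_j,y_j)$ is interior to $\mathcal K$.

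\smallskip
\emph{Step 2: the contradiction.} At $(\bar x,\bar y)$ the Hessian of $\psi=j(\Phi^-)^3$ has the form $-\kappa D^2\Phi+\kappa'D\Phi\otimes D\Phi$, with $\kappa\ge0$. Take $J$ and $Z$ from Lemma \ref{cone}, and apply \eqref{sums} with $\xi=J\eta$. The term with $\kappa'$ vanishes, and we get
$$Y\le J^tXJ-\kappa Z+2sI,\qquad F(Y)\ge f(v(\bar y))+A,\qquad F(X)\le f(u(\bar x)).$$
By $(H_0)$ and $(H_2)$, $F(J^tXJ)=\mu^2F(X)$. Hence $(H_1)$ gives
\begin{equation}\label{final}
f(v(\bar y))+A\le\mu^2f(u(\bar x))-\kappa\,\M^-(Z)+2N\beta s .
\end{equation}
Now $t_1\le u(\bar x)<\tilde v(\bar y)<v(\bar y)$, so $0\le f(u(\bar x))\le f(v(\bar y))$. Since $\mu\le1$ and $\M^-(Z)\ge0$, we obtain $A\le2N\beta s$. This is false for small $s$, and \eqref{claim} is proved.

\smallskip
\emph{Step 3: conclusion.} Let $y\in S_\eps$. For small $h$ the pair $(y+he(y),y)$ belongs to $\mathcal R$. Letting $h\to0$ in \eqref{claim}, we find $v-u\le Ab$ in $S_\eps$. Exchanging $u$ and $v$ gives (i).

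If $f$ is nondecreasing on $\R$, then $\M^+(D^2(v-u))\ge0$ in $\{v>u\}$. By (i), $v-u$ tends to zero on the whole boundary of this set. The maximum principle shows that the set is empty. By symmetry $u=v$, which is (ii).
\end{proof}

\section{Discussion and further applications}\label{s4}

Hypothesis $(H_3)$ cannot be weakened to continuity, as one sees by adapting the classical example of \cite{GNN}. For $|x_0|=1/8$ let
$$u(x)=\frac{\big((|x|-\frac12)^+\big)^4}{1-|x|}-\Big(\big(\tfrac1{16}-|x-x_0|^2\big)^+\Big)^4 .$$
In $\{u>0\}$ this is a strictly increasing function of $|x|$, and in $\{u<0\}$ it is a strictly increasing function of $|x-x_0|$. Hence $\Delta u=f(u)$ in $B$ for a continuous $f$, which is positive on $(0,\infty)$. Yet $u$ is not radial. So a one-sided Lipschitz bound matters at each finite level, although by Theorem \ref{Tsym} its size at infinity does not.

\medskip
The proof of Theorem \ref{Tsym} relies on the blow-up of the gradient rather than that of the solution. It therefore also applies to the Dirichlet problem of \cite{GNN,MN}, for one equation, when the nonlinearity has a nonintegrable singularity at zero with arbitrary oscillations.

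\begin{teo}\label{Tsing}
Let $k\in C(0,\infty)$ be the sum of a locally Lipschitz function and a nondecreasing function on $(0,\infty)$. Assume that $k\ge0$ near $0$ and $\int_0^1k=\infty$. If $v\in C(\overline B)$ solves
$$F(D^2v)+k(v)=0\ \text{ and }\ v>0\ \text{ in }B,\qquad v=0\ \text{ on }\partial B,$$
then $v$ is radial and $\partial_rv<0$ for $0<r<1$.
\end{teo}

\begin{proof}
Let $T=1+\max v$ and $u=T-v$. Then $\tilde F(D^2u)=f(u)$, where $f(t)=k(T-t)$ and $\tilde F(X)=-F(-X)$ satisfies $(H_0)$--$(H_2)$. Also $u<T$ in $B$, and $u\to T$ at $\partial B$. Define $g,G,\Gamma$ by \eqref{defs} for $\tilde F$. As $t\to T$ we have $\Gamma\to\infty$, $G/\Gamma\to1$ and $\int_0^t\sqrt\Gamma=o(\Gamma)$. So Lemmas \ref{comp} and \ref{flat} hold, with the same proofs, when the upper limit $+\infty$ of the levels is replaced by $T$. Now $\Psi(t)\le C(T-t)/p(t)$.

Fix a small $\eps>0$. The $L^1$ norm of $(\Gamma^{-1/2})'$ on $(T-4h,T)$ tends to zero with $h$. For small $h$, the maximal inequality thus gives $t\in(T-3h,T-2h)$ with
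$$\Gamma(t-s)^{-1/2}-\Gamma(t+s)^{-1/2}\le\eps s/h\qquad\text{for }0<s\le h .$$
With $P=p(t)$ we also have $P^{-1}\le\eps$ and $\Psi(t-h)\le\eps h$. Arguing as for \eqref{avg} and \eqref{lin}, we get $\int_{t-s}^{t+s}|g|\le C\eps P^3s/h$ for $s\le2h/P$, and
$$\frac Ph\,(u(x)-t)=\frac{P^2}h\,(|x|-|x_0|)+O(\eps)\qquad\text{if }u(x_0)=t\text{ and }P|u(x)-t|\le2h .$$
Hence Lemma \ref{grad} applies to $z\mapsto Ph^{-1}\big(u(x_0+hP^{-2}z)-t\big)$. This gives \eqref{normal}, with $C\eps$ in place of $\eps$, for levels arbitrarily close to $T$. The moving planes argument in the proof of Theorem \ref{Tsym} then applies. In its last step, $U^\lambda\not\equiv0$ because $u<T$ in $B$.
\end{proof}

The margin in \eqref{mu} allows a weight in Theorem \ref{Tuniq}. Let $c$ be positive and Lipschitz on $\overline\Omega$. For small $\eps$, \eqref{mu} gives $\mu^2c(\bar x)\le c(\bar y)$, which is all that \eqref{final} requires. So the theorem also holds for $F(D^2u)=c(x)f(u)$.

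\medskip
Two questions are left open. The first is the conjecture of Brezis when $\theta=0$. In that case $f$ changes sign infinitely often, and its negative part asymptotically cancels its positive part along a sequence of levels. The lower bound for $p$ in \eqref{pprop}, on which our estimates rest, is then lost. The second is whether Theorem \ref{Tuniq} holds in all Lipschitz domains. Lemma \ref{cone} needs the normal to $\partial\Omega$ to stay close to a smooth vector field.

\end{document}
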